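\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Ornstein--Zernike Asymptotics in Quasi-Periodic Potentials]{Ornstein--Zernike Asymptotics for Brownian Motion in Planar Quasi-Periodic Potentials of Any Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact asymptotics of the Green function of planar Brownian motion in a smooth quasi-periodic potential with up to four frequencies. The class includes moir\'e potentials and potentials with five-, eight-, ten- and twelvefold symmetry. The potential may be arbitrarily large, and every energy below the spectrum is allowed. Outside a closed set of directions of Hausdorff dimension less than one, the Lyapunov exponent is infinitely differentiable, its unit circle has positive curvature, and the Green function obeys the Ornstein--Zernike law with smooth quasi-periodic amplitudes. In particular the Lyapunov norm is strictly convex. In the same directions the variational formula of Schroeder and Rue\ss{} has a unique smooth minimiser.
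\end{abstract}

\maketitle

\section{Introduction and Results}

The Green function of Brownian motion killed by a stationary potential decays exponentially. The rate is a norm, called the Lyapunov exponent, see \cite[Chapter 5]{Szn98}. Schroeder \cite{Sch88} found a variational formula for this norm in periodic potentials, and Rue\ss{} \cite{Rue14} extended it to stationary ergodic potentials. The formula does not tell whether the norm is smooth or strictly convex, whether the infimum is attained, or how the Green function behaves beyond the exponential scale. For periodic potentials Floquet theory answers these questions. Here we answer them for a class of quasi-periodic potentials, with no smallness assumption.

Let $\Omega=\R^N/\Z^N$, and let $\E$ denote integration over $\Omega$ with respect to Lebesgue measure. A matrix $A\in\R^{N\times2}$ defines the action $\omega\mapsto\omega+Ax$ of $x\in\R^2$. For a function $F$ on $\Omega$ we write $F_\omega(x):=F(\omega+Ax)$, and $\nabla F$, $\Delta F$ denote derivatives in $x$. Given $V:\Omega\to\R$ and a planar Brownian motion $Z$, the Green function $g(x,\cdot,\omega)$ is the density of the measure
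\[
B\mapsto E_x\bigg[\int_0^\infty\exp\bigg\{-\int_0^tV_\omega(Z_s)ds\bigg\}1_B(Z_t)dt\bigg].
\]
It is the kernel of $(-\frac12\Delta+V_\omega)^{-1}$. The Lyapunov exponent is the almost sure limit
\[
\alpha(y):=\lim_{r\to\infty}-\frac1r\ln g(0,ry,\omega).
\]
For the nonnegative potentials considered in \cite{Sch88,Rue14} one has
\begin{align}\label{eq:var}
\alpha(y)=2\inf_{f,\phi}\bigg(\E\bigg[\frac{|\nabla f|^2}{8f}+Vf\bigg]\,\E\bigg[\frac{|\phi|^2}{2f}\bigg]\bigg)^{1/2}.
\end{align}
Here $f$ is a probability density bounded away from zero, $\phi$ is a vector field with $\nabla\cdot\phi=0$ and $\E\phi=y$, and both are bounded together with all their derivatives in $x$.

\subsection*{Periodic and random potentials}
In a periodic potential on $\R^d$, each direction carries a positive Bloch solution $e^{p\cdot x}\psi(x)$ with periodic $\psi$. The Green function is asymptotic to $|z|^{-(d-1)/2}e^{-\alpha(z)}$ times an amplitude built from these solutions, see Babillot \cite{Bab88} and Murata and Tsuchida \cite{MT03}. This is the Ornstein--Zernike law. For random walk in an i.i.d.\ potential, diffusive behaviour of this kind is known for weak disorder in $d\ge4$ \cite{IV12}. In the plane it is not expected for any i.i.d.\ disorder, compare \cite{Zyg13}.

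\subsection*{Quasi-periodic potentials}
On $\Omega$ the equation for $\psi$ is degenerate and has small divisors. The function $\ln\psi$ is a corrector of a viscous Hamilton--Jacobi equation, and correctors in non-periodic media are a well-known difficulty, see \cite{LS03}. The constructions of quasi-periodic solutions in $d\ge2$ that we know from the literature are perturbative. Kozlov \cite{Koz83a,Koz83b} obtained positive quasi-periodic ground states for small potentials by a KAM scheme. Karpeshina and Shterenberg \cite{KS19} constructed extended states in the plane at high energy.

Large potentials do behave differently. On the line, the ground state may be localised \cite{FSW90}. Moreover, as the strength of $V$ tends to infinity the problem formally becomes a geodesic problem, whose norm typically has a dense set of corners even in the periodic case, see \cite{Ban94}. We show that in the plane no finite strength destroys the Ornstein--Zernike law, except in a small set of directions.

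\subsection*{Assumptions}
Throughout, $V\in C^\infty(\Omega)$ and the following two conditions hold.
\begin{itemize}
\item[(D)] There are $c>0$ and $0<\nu<3/2$ such that $|A^Tk|\ge c|k|^{-\nu}$ for all $k\in\Z^N\setminus\{0\}$.
\item[(E)] The spectrum of $-\frac12\Delta+V_\omega$ in $L^2(\R^2)$ is contained in $(0,\infty)$.
\end{itemize}
By (D) every orbit is dense, so the spectrum does not depend on $\omega$. Adding a constant to $V$ shows that (E) covers every energy below the spectrum. Condition (D) holds in the following cases.
\begin{itemize}
\item $N\le4$ and almost every $A$. By the Borel--Cantelli lemma any $\nu>(N-2)/2$ will do.
\item Quasicrystals: the rows of $A$ form a $\Z$-basis of $\Z[e^{2\pi i/n}]\subset\R^2$ with $n\in\{5,8,10,12\}$. Then $\nu=1$, because the algebraic norm of $A^Tk$ is a nonzero integer.
\item Moir\'e potentials: the frequencies are generated by two copies of the square or the triangular lattice, twisted by almost any angle. Any $\nu>1$ will do. Indeed, distinct lengths of order $K$ differ by at least $c/K$. There are $O(K^{2+\epsilon})$ pairs of vectors of equal length of order $K$, and each pair excludes angles of measure $O(K^{-1-\nu})$.
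\end{itemize}

\section*{Results}

\subsection*{Ornstein--Zernike asymptotics}

\begin{theorem}\label{t:main}
Assume (D) and (E). There is an open cone $\UU\subset\R^2\setminus\{0\}$ with the following properties.
\begin{enumerate}
\item The Hausdorff dimension of $S^1\setminus\UU$ is bounded by a constant less than one which depends only on $\nu$.
\item $\alpha\in C^\infty(\UU)$ and $\Delta\alpha>0$ on $\UU$. In particular, the unit ball of $\alpha$ is strictly convex.
\item There are positive functions $\psi_\pm\in C^\infty(\UU\times\Omega)$, homogeneous of degree zero in the first variable, such that for all $y\in\UU$ and $\omega\in\Omega$ the functions
\[
x\mapsto e^{\pm\nabla\alpha(y)\cdot x}\,\psi_\pm(y,\omega+Ax)
\]
solve $\frac12\Delta u=V_\omega u$. As $|z|\to\infty$,
\begin{align}\label{eq:OZ}
g(0,z,\omega)=(1+o(1))\bigg(\frac{\Delta\alpha(z)}{2\pi}\bigg)^{1/2}\psi_+(z,\omega)\,\psi_-(z,\omega+Az)\,e^{-\alpha(z)},
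\end{align}
uniformly for $\omega\in\Omega$ and for $z/|z|$ in compact subsets of $\UU$.
\end{enumerate}
\end{theorem}

Since $\Delta\alpha$ is homogeneous of degree $-1$, the prefactor in \eqref{eq:OZ} is of order $|z|^{-1/2}$. Strict convexity follows from the first part of (2) because $\UU$ is dense.

Exceptional directions have to be allowed for. Suppose the second column of $A$ vanishes, so that $V_\omega$ depends only on $x_1$. If $e_2\in\UU$, then $\nabla\alpha(e_2)$ is parallel to $e_2$ by symmetry, and $\psi_+$ is a positive quasi-periodic ground state on the line. This is impossible if the one-dimensional Lyapunov exponent is positive at the bottom of the spectrum. Two-frequency potentials with this property are treated in \cite[Section 8]{LXZZ26}. We claim nothing for $d\ge3$, or for $N\ge5$, where (D) cannot hold.

\subsection*{The variational formula}

\begin{corollary}\label{c:var}
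For $y\in\UU$ formula \eqref{eq:var} holds, and the infimum is attained by exactly one pair $(f,\phi)$, up to null sets. Both $f$ and $\phi$ are smooth on $\Omega$, and $f$ is proportional to $\psi_+(y,\cdot)\psi_-(y,\cdot)$.
\end{corollary}

\subsection*{Quenched free energy}
Let $E^p$ refer to Brownian motion with drift $p$ started at $0$.

\begin{corollary}\label{c:free}
There is a smooth function $\Lambda$ on a neighbourhood of $\nabla\alpha(\UU)$ such that for each $p$ in this neighbourhood
\[
\sup_{\omega\in\Omega,\,t\ge0}\bigg|\ln E^p\bigg[\exp\bigg\{-\int_0^tV_\omega(Z_s)ds\bigg\}\bigg]-t\Lambda(p)\bigg|<\infty.
\]
The Hessian of $\Lambda(p)+|p|^2/2$ is positive definite.
\end{corollary}

\subsection*{Method}
Shifting $\omega$ by $\eta$ changes $\ln g$ over a distance $T$ by a second-order term which is bounded on one side by $CT|\eta|^2$. By (D), a typical box of size $T\times\sqrt T$ fills $\Omega$ much more finely than $T^{-1/2}$. This gap replaces the small parameter of KAM theory. We use it three times: to bound the fluctuations of $\ln g$ by $T^\epsilon$, to construct H\"older continuous Bloch solutions, and to show that these are smooth. The last step relies on coordinates in which the tilted diffusion has Gaussian bounds. It has no analogue for geodesics. The Nash--Moser theorem then gives openness and curvature, and a local limit theorem gives \eqref{eq:OZ}.

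Several ingredients have precedents. Lemma \ref{l:pieces} adapts the convex hull arguments of Alexander \cite{Ale97} and Tessera \cite{Tes18}. Lemma \ref{l:cross} is a form of the total positivity of planar hitting kernels, compare \cite{Fom01}. Lemma \ref{l:coord} is a univalence statement of the kind studied in \cite{AN01}. Estimate \eqref{eq:EG} is modelled on Evans and Gomes \cite{EG01}, and Lemma \ref{l:linear} follows Kozlov \cite{Koz78}.

\subsection*{Organisation of this article}
Section \ref{s:prelim} collects estimates on $g$ and defines admissible directions. Theorem \ref{t:main} is proved in Section \ref{s:proof}. The Appendix contains the proofs of two lemmas from Section \ref{s:prelim} and of the corollaries.

\section{Notation and Preliminaries}\label{s:prelim}

Positive constants $c$, $C$ may depend on $A$, $V$, a fixed direction $y$ and fixed exponents. They never depend on $\omega$, on points or on scales. We write $\osc=\sup-\inf$, and $v^\perp$ for the rotation of $v\in\R^2$ by a right angle. A \emph{solution} is a solution of $\frac12\Delta u=V_\omega u$. We often omit $\omega$.

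\subsection*{The travel cost}
Let $k_t(x,z)$ be the Feynman--Kac kernel. It is at most $e^{Ct}$ times the Gaussian kernel. By (E) and the semigroup property it is at most $Ce^{-ct}$ for $t\ge1$. A weighted geometric mean of the two bounds gives
\begin{align}\label{eq:kernel}
k_t(x,z)\le Ct^{-1}\exp\{-ct-c|x-z|^2/t\}.
\end{align}
In particular $E_x[\exp\{-\int_0^tV_\omega(Z_s)ds\}]\to0$. The Feynman--Kac formula therefore yields a \emph{maximum principle}: a bounded solution in an open set which vanishes continuously on the boundary is zero.

Set $a(x,z,\omega):=-\ln g(x,z,\omega)$ if $|x-z|\ge1$, and $a(x,z,\omega):=0$ otherwise. This function is symmetric in $x,z$, and $a(x,z,\omega)=a(0,z-x,\omega+Ax)$.

\begin{lemma}\label{l:cost}
For all $x,z,w\in\R^2$ and $\omega\in\Omega$:
\begin{enumerate}
\item $c|x-z|-C\le a(x,z)\le C|x-z|$ and $|a(x,z)-a(x,w)|\le C(1+|z-w|)$.
\item $a(x,z)\le a(x,w)+a(w,z)+C$.
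\item There is $z'$ with $\max\{a(x,z'),a(z',z)\}\le\frac12a(x,z)+C\ln(2+|x-z|)$.
\item $a(x,z,\cdot)$ is continuous, and for $\eta\in\R^N$,
\[
a(x,z,\omega+\eta)+a(x,z,\omega-\eta)-2a(x,z,\omega)\le C|x-z||\eta|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from \eqref{eq:kernel}, the boundedness of $V$, and the interior estimate $|\nabla\ln u|\le C$ for positive solutions.

(2) By (1) we may assume that the three points have mutual distances at least $2$. Let $q$ be the expectation of $\exp\{-\int V_\omega\}$ up to the hitting time of $B(w,1)$, starting from $x$. The strong Markov property and (1) give $g(x,z)\ge cq\,g(w,z)$ and $g(x,w)\le Cq$.

(3) We may assume that $|x-z|$ is large. Let $\chi$ be the indicator of $\{w:a(x,w)\le a(x,z)/2\}$, mollified with radius one. Then $\chi=1$ on $B(x,2)$, $\chi=0$ on $B(z,2)$, and the support of $\chi$ has area at most $C|x-z|^2$. On the support $D$ of $\nabla\chi$ we have $|a(x,w)-a(x,z)/2|\le C$. Now
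\[
g(x,z)=\int g(x,w)\big(-\tfrac12\Delta+V_\omega\big)\big(\chi g(\cdot,z)\big)(w)dw\le C\int_Dg(x,w)g(w,z)dw.
\]
Take for $z'$ a point of $D$ at which the last integrand is maximal.

(4) Let $|x-z|\ge1$, and let $\ell(t)$ be the logarithm of the Green function of $V+t$ at $(x,z,\omega)$. By H\"older's inequality $\ell$ is convex. By \eqref{eq:kernel}, $\ell(-t_0)\le C$ for some $t_0>0$. This gives continuity in $\omega$ by dominated convergence. It also gives $\ell(0)-\ell(t)\le(t/t_0)(\ell(-t_0)-\ell(0))\le Ct|x-z|$ for $t\ge0$. Since $\frac12(V_{\omega+\eta}+V_{\omega-\eta})\le V_\omega+C|\eta|^2$, the Cauchy--Schwarz inequality shows
$g(x,z,\omega+\eta)g(x,z,\omega-\eta)\ge\exp\{2\ell(C|\eta|^2)\}$.
\end{proof}

By (1), (2) and the subadditive ergodic theorem, $\alpha$ exists and is a norm, and
\begin{align}\label{eq:sub}
\alpha(z)\le\max_\omega a(0,z,\omega)+C.
\end{align}
We use (4) through two elementary facts. Let $F$ be continuous on $\Omega$ with $F(\omega+\eta)+F(\omega-\eta)-2F(\omega)\le K|\eta|^2$, and let $\omega_*$ be a minimiser of $F$. Then
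\begin{align}\label{eq:semi}
F(\omega_*+\eta)\le\min F+K|\eta|^2,\qquad\operatorname{Lip}F\le(2K\osc F)^{1/2}.
\end{align}
For the second bound, note that $F-K|\cdot|^2/2$ is concave on $\R^N$. So at each $\omega$ there is $\zeta$ with $F(\omega+\eta)\le F(\omega)+\zeta\cdot\eta+K|\eta|^2/2$ for all $\eta$. Now take $\eta=-\zeta/K$.

\subsection*{Admissible directions}
Fix $\kappa\in(4\nu/3,2)$. Then fix $\delta\in(0,1/48)$ so small that, with $\gamma:=\frac12+6\delta$,
\begin{align}\label{eq:delta}
\kappa(\gamma+\delta)<1-4\delta,\qquad\delta<3\kappa/2-2\nu.
\end{align}
Let $\alpha$ be differentiable at $y$, where $\alpha(y)=1$. Put $p:=\nabla\alpha(y)$, and let $e$ be a unit vector with $p\cdot e=0$. We write $z=z_\parallel y+z_\perp e$, so that $z_\parallel=p\cdot z$, and define
\begin{gather*}
\beta(z):=\alpha(z)-p\cdot z\ge0,\qquad Q_r:=\{z:|z_\parallel|\le r,\ |z_\perp|\le r^{1/2-2\delta}\},\\
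I(T):=\{t:\beta(Ty+te)\le1\}=:[-W_-(T),W_+(T)],\qquad W:=W_-+W_+.
\end{gather*}
The function $\beta$ is convex and homogeneous, and $\beta(z+ty)$ is nonincreasing in $t$. Hence $I(T)$ increases with $T$ and $W(2T)\le2W(T)$. Also $c\le W_\pm(T)\le CT$ for $T\ge1$. We call $y$ \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] $W_\pm(T)\ge T^{-\delta}(T/r)^{1/2}W_\pm(r)$ for all large $T$ and all $1\le r\le T$.
\item[(A2)] For all large $r$ the set $AQ_r$ is $r^{-\gamma}$-dense in $\Omega$.
\end{itemize}
If $y$ is admissible, then so is $-y$. The case $r=1$ of (A1) gives
\begin{align}\label{eq:width}
W_\pm(T)\ge cT^{1/2-\delta}.
\end{align}
The next two lemmas are proved in the Appendix.

\begin{lemma}\label{l:adm}
The set of directions which are not admissible has Hausdorff dimension at most $1-\delta/4$.
\end{lemma}

\begin{lemma}\label{l:linear}
Let $\rho>0$, $J$ and $F$ be smooth on $\Omega$, where $J$ is a vector field with $\nabla\cdot J=0$, and $\E F=0$. Then $\frac12\nabla\cdot(\rho\nabla w)+J\cdot\nabla w=F$ has exactly one solution $w\in C^\infty(\Omega)$ with $\E w=0$. The map $(\rho,J,F)\mapsto w$ is smooth tame in the sense of \cite{Ham82}.
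\end{lemma}

\section{Proof of the Asymptotics}\label{s:proof}

Fix an admissible $y$. We use the notation introduced above, and set
\[
\bar a(x,z,\omega):=a(x,z,\omega)-p\cdot(z-x).
\]

\subsection{Subpolynomial Fluctuations}

\begin{proposition}\label{p:fluct}
Let $1/(2\gamma)<\theta<1$ and $\epsilon>0$. For large $T$, all $\omega$ and $|z|\le T$,
\[
\beta(z+T^\theta y)-T^\epsilon\le\bar a(0,z,\omega)\le\beta(z-T^\theta y)+T^\epsilon.
\]
\end{proposition}

We first realise $\alpha(z)$ by a few pieces, each of which may choose its own $\omega$. Let $m(z):=\min_\omega a(0,z,\omega)$.

\begin{lemma}\label{l:pieces}
For large $T$ there is $M\le C\ln T$ such that every $z$ with $|z|\le2T$ can be written as $z_1+\dots+z_M$ with $|z_i|\le CT$ and $\sum_im(z_i)\le\alpha(z)+C\ln^2T$.
\end{lemma}

\begin{proof}
For $j\ge0$ let $S_j:=\{z:m(z)\le2^j+K(j+2)\}$, and let $\hat S_j$ be its convex hull. Elements of $S_j$ have norm at most $CK2^j$. If the constant $K$ is large enough, Lemma \ref{l:cost}(3) gives $S_j\subset S_{j-1}+S_{j-1}$. Hence $\hat S_j\subset2\hat S_{j-1}$. If $\alpha(z)<2^j$, then $2^nz\in S_{j+n}$ for large $n$, and so $z\in\hat S_j$. By Carath\'eodory's theorem each point of $\hat S_j$ is a convex combination of three points of $S_j$, one of which has weight at least $1/3$. Thus
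\begin{align}\label{eq:cara}
n\hat S_j\subset S_j+(n-1)\hat S_j\qquad\text{for integers }n\ge3.
\end{align}

Let $\lfloor\alpha(z)\rfloor+1=\sum_j\epsilon_j2^j$ be the binary expansion. Then $z\in\sum_j\epsilon_j\hat S_j$. We go through the levels $j$ from the top. At each level we split off elements of $S_j$ by \eqref{eq:cara} until at most two copies of $\hat S_j$ remain. If $j\ge1$, we replace each remaining copy by two copies of $\hat S_{j-1}$. No level ever holds more than five copies, so at most three elements are split off per level. The numbers $2^j$ attached to these elements add up to at most $\alpha(z)+1$. What is left at level $0$ is bounded and forms the last piece. Adding zeros makes $M$ independent of $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:fluct}]
Let $F(r)$ be the supremum of $\max\{1,\bar a(0,\zeta,\omega)\}$ over all $\omega$ and $\zeta\in2ry+Q_r$. Put $r:=T^{1/(2\gamma)}$ and let $|z|\le CT$. By (A2), for any $\omega$ there is $\zeta\in2ry+Q_r$ such that $\omega+A\zeta$ is within $T^{-1/2}$ of a minimiser of $a(0,z,\cdot)$. The vector $4ry-\zeta$ also lies in $2ry+Q_r$. Make the steps $\zeta$, $z$ and $4ry-\zeta$ in turn. Lemma \ref{l:cost}(2), (4) and \eqref{eq:semi} give
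\begin{align}\label{eq:connect}
\max_\omega\bar a(0,z+4ry,\omega)\le m(z)-p\cdot z+2F(r)+C.
\end{align}
Together with \eqref{eq:sub} this shows
\begin{align}\label{eq:low}
\bar a(0,z,\omega)\ge\beta(z+4ry)-2F(r)-C.
\end{align}
For $|z|\le T$, apply Lemma \ref{l:pieces} to $z-4Mry$, apply \eqref{eq:connect} to each piece, and concatenate. We obtain
\begin{align}\label{eq:up}
\bar a(0,z,\omega)\le\beta(z-4Mry)+C\ln T\,(F(r)+\ln T).
\end{align}
Take $z\in2Ry+Q_R$ and $T=CR$. By \eqref{eq:width} the first term is at most one, so
\[
F(R)\le C\ln R\,\big(F((CR)^{1/(2\gamma)})+\ln R\big).
\]
The number $\limsup_{R\to\infty}\ln F(R)/\ln R$ lies in $[0,1]$ and is at most $1/(2\gamma)$ times itself. So it is zero. The claim follows from \eqref{eq:low}, \eqref{eq:up} and the monotonicity of $\beta$ in the direction $y$.
\end{proof}

We note three consequences, valid for every $\epsilon>0$ and large $r$:
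\begin{align}
\bar a(0,z)&\ge-C(1+|z|)^\epsilon&&\text{for all }z,\label{eq:c1}\\
\bar a(0,z)&\le Cr^\epsilon&&\text{for }z\in2ry+Q_r,\label{eq:c2}\\
\bar a(0,z)&\ge c|z_\perp|/W(r)-Cr^\epsilon&&\text{for }0\le z_\parallel\le3r.\label{eq:c3}
\end{align}
Only \eqref{eq:c3} needs a comment. For $|z|\ge C_1r$ with $C_1$ large it follows from Lemma \ref{l:cost}(1). For $|z|\le C_1r$ use Proposition \ref{p:fluct} and the bound $\beta(4ry+te)\ge|t|/W(4r)-1$, which holds by convexity.

\subsection{Continuous Bloch Solutions}
A \emph{Bloch pair} for $p\ne0$ consists of two positive continuous functions $\psi_\pm$ on $\Omega$ such that $u_\pm(x):=e^{\pm p\cdot x}\psi_\pm(\omega+Ax)$ are solutions for every $\omega$.

\begin{proposition}\label{p:bloch}
There is a H\"older continuous Bloch pair for $p=\nabla\alpha(y)$.
\end{proposition}

Planarity enters through the following lemma. Let $\Pi$ be an open half-plane and $g_\Pi$ its Dirichlet Green function. For $z\in\Pi$ and $w\in\partial\Pi$ let $\pi(z,w)>0$ be half the inner normal derivative of $g_\Pi(z,\cdot)$ at $w$. By the strong Markov property,
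\begin{align}\label{eq:poisson}
g(x,z)=\int_{\partial\Pi}g(x,w)\pi(z,w)dw\qquad\text{for }x\notin\overline\Pi.
\end{align}
The boundary gradient estimate and $g_\Pi\le g$ give $\pi(z,w)\le Cg(z,w)$ for $|z-w|\ge2$.

\begin{lemma}\label{l:cross}
Let $z\ne z'$ be in $\Pi$ and $\lambda>0$. Then $\pi(z,\cdot)-\lambda\pi(z',\cdot)$ does not have strictly alternating signs at four successive points of $\partial\Pi$.
\end{lemma}

\begin{proof}
Let $u:=g_\Pi(z,\cdot)-\lambda g_\Pi(z',\cdot)$. By the maximum principle, every component of $\{u>0\}$ contains $z$ and every component of $\{u<0\}$ contains $z'$. So both sets are connected. Alternating signs at $w_1<w_2<w_3<w_4$ would give disjoint arcs in $\Pi$ joining $w_1$ to $w_3$ and $w_2$ to $w_4$. This contradicts the Jordan curve theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:bloch}]
Let $T$ be large and $\epsilon:=\delta/4$. Let $D_T$ be the set of $z$ with $T\le z_\parallel\le2T$ and $z_\perp$ in the middle half of $I(T/2)$. Define
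\[
\varphi_T(\omega):=-\frac1{|D_T|}\int_{D_T}\bar a(0,z,\omega)dz,\qquad R:=\{x:|x_\parallel|\le T^{1-\delta},\ |x_\perp|\le T^{-\delta}W(T)\}.
\]
Proposition \ref{p:fluct} gives
\begin{align}\label{eq:window}
|\bar a(x,z,\omega)|\le CT^\epsilon\qquad\text{for }x\in R,\ z\in D_T\cup D_{2T}.
\end{align}
By Lemma \ref{l:cost}(4) and \eqref{eq:semi}, $\operatorname{Lip}\varphi_T\le CT^{(1+\epsilon)/2}$. A translation by $x\in R$ changes only a fraction $CT^{-\delta}$ of $D_T$ or $D_{2T}$. Hence, for $S\in\{T,2T\}$ and $x\in R$,
\begin{align}\label{eq:shift}
\varphi_S(Ax)=-\frac1{|D_S|}\int_{D_S}\bar a(x,z,0)dz+O(T^{\epsilon-\delta}).
\end{align}
In Steps 1 to 3 we take $\omega=0$.

\emph{Step 1: boxes and intervals.} Put $r:=T^{1-8\delta}$, $L:=T^\delta W(r)$ and $M:=\lfloor T^\delta/4\rfloor$. By (A1), $W(T)\ge T^{3\delta}W(r)$. So the boxes $B_j:=3jLe+Q_r$, $1\le j\le M$, lie in $R$. By (A2) and $\delta<1/48$, each set $AB_j$ is $T^{-1/2-\delta}$-dense in $\Omega$. Let $\Pi:=\{x_\parallel>2r\}$. The intervals $\Gamma_j:=\{w\in\partial\Pi:|w_\perp-3jL|\le L\}$ are disjoint.

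Let $x\in B_j$ and $z\in D_T\cup D_{2T}$. By \eqref{eq:c1}, \eqref{eq:c3} and \eqref{eq:window}, the fraction of the integral \eqref{eq:poisson} that comes from outside $\Gamma_j$ is at most
\begin{align}\label{eq:tail}
C\int_{|t|\ge L/2}\exp\{-c|t|/W(r)+C(T+|t|)^\epsilon\}dt\le\frac1T.
\end{align}
To see the last inequality, substitute $u=|t|/W(r)\ge T^{4\epsilon}/2$ and note that $(T+|t|)^\epsilon\le Cu^{1/4+\epsilon}$.

\emph{Step 2: total oscillation.} Let $z\in D_T$ and $z'\in D_{2T}$ be distinct, and put $f_{z,z'}:=\ln g(\cdot,z)-\ln g(\cdot,z')$. By \eqref{eq:tail}, the function $\ln\pi(z,\cdot)-\ln\pi(z',\cdot)$ takes on $\Gamma_j$ a value at least $\max_{B_j}f_{z,z'}-2/T$, and a value at most $\min_{B_j}f_{z,z'}+2/T$. By Lemma \ref{l:cross} it cannot cross one level within three disjoint intervals. So every real number lies in at most two of the (possibly empty) intervals
\[
\big(\min\nolimits_{B_j}f_{z,z'}+2/T,\ \max\nolimits_{B_j}f_{z,z'}-2/T\big).
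\]
With \eqref{eq:window} we conclude
\[
\sum_{j=1}^M\osc_{B_j}f_{z,z'}\le2\osc_Rf_{z,z'}+4M/T\le CT^\epsilon.
\]

\emph{Step 3: convergence.} By Step 2 there is $j$ for which the average of $\osc_{B_j}f_{z,z'}$ over $D_T\times D_{2T}$ is at most $CT^{\epsilon-\delta}$. By \eqref{eq:shift}, the oscillation of $\varphi_T-\varphi_{2T}$ on $AB_j$ is at most $CT^{\epsilon-\delta}$. The density of $AB_j$ and the Lipschitz bound give
\[
\osc_\Omega(\varphi_T-\varphi_{2T})\le CT^{-\delta/2}.
\]
Thus $\varphi_T-\E\varphi_T$ converges uniformly along $T=2^n$ to some $\varphi$, with error $O(T^{-\delta/2})$. In view of the Lipschitz bound, $\varphi$ is H\"older continuous.

\emph{Step 4: the equation.} Let $T=2^n$ and let $j$ be as in Step 3. Choose $z\in D_T$ such that the average of $\osc_{B_j}f_{z,z'}$ over $z'$ is at most $CT^{\epsilon-\delta}$. By \eqref{eq:shift}, the oscillation of $\ln g(x,z,0)-p\cdot x-\varphi(Ax)$ over $x\in B_j$ tends to zero. Given $\omega$, choose $x_T\in3jLe+Q_{r/2}$ with $Ax_T\to\omega$. Then, locally uniformly in $x$,
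\[
\frac{g(x_T+x,z,0)}{g(x_T,z,0)}\to\exp\{p\cdot x+\varphi(\omega+Ax)-\varphi(\omega)\}.
\]
The potentials converge uniformly to $V_\omega$, so the limit is a solution. Set $\psi_+:=e^\varphi$. The same argument for $-y$ gives $\psi_-$.
\end{proof}

\subsection{Harmonic Coordinates}\label{s:coord}
In this subsection $\psi_\pm$ is any Bloch pair, for any $p\ne0$. By elliptic regularity, all derivatives of $\psi_\pm$ in $x$ are continuous on $\Omega$. Put
\[
\rho:=\psi_+\psi_-,\qquad h:=\tfrac12\ln(u_+/u_-).
\]
Then $h(x)-p\cdot x$ is bounded. The field $\rho\nabla h=\frac12(u_-\nabla u_+-u_+\nabla u_-)$ is divergence-free. So there is a function $s$ on $\R^2$ with $\nabla s=\rho(\nabla h)^\perp$ and $s(0)=0$.

\begin{lemma}\label{l:coord}
We have $c\le|\nabla h|\le C$, and $(h,s)$ is a bi-Lipschitz diffeomorphism of $\R^2$.
\end{lemma}

\begin{proof}
Fix $x_0$ and let $h_0:=h(x_0)$. The set $\{h>h_0\}$ contains a half-plane $\{p\cdot x>K\}$. A component which misses this half-plane lies in a strip, where the solution $u_+-e^{2h_0}u_-$ is bounded. This is excluded by the maximum principle. So $\{h>h_0\}$ is connected, and so is $\{h<h_0\}$.

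Suppose $\nabla h(x_0)=0$. By \cite{HW53}, the leading term of $h-h_0$ at $x_0$ is a nonzero homogeneous harmonic polynomial of degree at least two. So four short segments issue from $x_0$ on which $h-h_0$ has alternating signs. By the Jordan curve theorem, the two sets cannot then both be connected. Hence $\nabla h$, which is a continuous function on $\Omega$, has no zero. The derivative of $(h,s)$ and its inverse are therefore bounded, and Hadamard's global inverse function theorem applies.
\end{proof}

Let $X$ be the diffusion with generator $\LL:=\frac12\Delta+\nabla\ln u_+\cdot\nabla$. Using $\nabla\cdot(\rho\nabla h)=0$, one computes
\begin{align}\label{eq:gen}
\LL=\frac1{2\rho}\nabla\cdot\rho\nabla+\nabla h\cdot\nabla=|\nabla h|^2\Big(\frac12\partial_h^2+\partial_h+\frac12\partial_s\rho^2\partial_s\Big).
\end{align}
Let $Y$ be the time change of $X$ that removes the factor $|\nabla h|^2$. Then $h(Y)$ is a Brownian motion with unit drift. Conditionally on its path, $s(Y)$ is a one-dimensional diffusion with a time-dependent, uniformly elliptic generator in divergence form. Its transition density $q_t$ preserves Lebesgue measure. By the theorems of Aronson \cite{Aro67} and Nash \cite{Nas58},
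\begin{gather}
ct^{-1/2}e^{-C(\sigma-\sigma_0)^2/t}\le q_t(\sigma_0,\sigma)\le Ct^{-1/2}e^{-c(\sigma-\sigma_0)^2/t},\label{eq:aronson}\\
|q_t(\sigma_0,\sigma)-q_t(\sigma_0,\sigma')|\le Ct^{-1/2}\big(|\sigma-\sigma'|/\sqrt t\big)^{c},\label{eq:nash}
\end{gather}
with constants that depend only on $\min\rho$ and $\max\rho$.

The Green function of $X$ is $g(x,z)u_+(z)/u_+(x)$, and $dh\,ds=\rho|\nabla h|^2dz$. So the Green function of $Y$ with respect to $dh\,ds$ is
\begin{align}\label{eq:G}
G(x,z)=\frac{g(x,z)}{u_+(x)u_-(z)}.
\end{align}
Write $h':=h(z)-h(x)$ and $s':=s(z)-s(x)$. For $|z-x|\ge1$, \eqref{eq:aronson} gives
\begin{align}\label{eq:Gbound}
G(x,z)\le C\int_0^\infty\exp\Big\{-\frac{(h'-t)^2}{2t}-\frac{c\,s'^2}t\Big\}\frac{dt}t\le C\exp\Big\{-\frac{c\,s'^2}{|z-x|}\Big\}.
\end{align}
Indeed, half of the exponent in the integral is at most $-cs'^2/|z-x|$, as one sees by distinguishing whether $t\le2(|h'|+|s'|)$. The integral with the other half is bounded.

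\subsection{Regularity}
We return to the Bloch pair of Proposition \ref{p:bloch}. So far it is only H\"older continuous transversally to the orbits.

\begin{proposition}\label{p:smooth}
$\psi_\pm\in C^\infty(\Omega)$.
\end{proposition}

Let $x\in Q_r$ and $z=2ry$. By \eqref{eq:c2} and \eqref{eq:G}, $G(x,z)\ge\exp\{-Cr^\delta\}$. Comparison with \eqref{eq:Gbound} shows that $|s(z)-s(x)|\le Cr^{(1+\delta)/2}$. Hence
\begin{align}\label{eq:wander}
|s|\le Cr^{(1+\delta)/2}\qquad\text{on }Q_r.
\end{align}
This yields an estimate for $\LL$ on $\Omega$. Start $X$ at $0$, and let $\tau$ be the first time at which $h(X)$ has increased by $3T$. Then $E\tau\le CT$. For a function $F$ on $\Omega$ let
\[
\|F\|_T:=\sup_\omega E\int_0^\tau|F(\omega+AX_t)|dt.
\]
Let $d_K(F)$ be the uniform distance from $F$ to the trigonometric polynomials on $\Omega$ of degree at most $K$ in each variable.

\begin{lemma}\label{l:mix}
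Let $T$ be large and $K:=T^{1/2+4\delta}$. If $w$ and its first two derivatives in $x$ are continuous on $\Omega$, then
\[
\osc w+\big\||\nabla w|^2\big\|_T^{1/2}\le C\big(\|\LL w\|_T+d_K(w)\big).
\]
\end{lemma}

\begin{proof}
Let $r:=T^{1-\delta}$. On $Q_r$ we have $|h-h(0)|\le T$ and, by \eqref{eq:wander}, $|s|\le\sqrt T$. Start $Y$ at any point of $Q_r$ and stop it on the curve $\{h=h(0)+2T\}$. With probability at least $1/2$ this takes a time in $[T/2,4T]$. By \eqref{eq:aronson}, the final value of $s$ has density at least $cT^{-1/2}$ on $[-\sqrt T,\sqrt T]$. So all these hitting distributions share a component of mass at least $c$. Dynkin's formula for $X$ gives
\[
\osc_{Q_r}w_\omega\le(1-c)\osc w+2\|\LL w\|_T.
\]
By (A2), $AQ_r$ is $T^{-1/2-5\delta}$-dense. Apply Bernstein's inequality to a best approximation of $w$ of degree $K$. This gives
\[
\osc w\le\osc_{Q_r}w_\omega+Cd_K(w)+CT^{-\delta}\osc w,
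\]
and the bound for $\osc w$ follows. Dynkin's formula for $(w-\min w)^2$ gives
$\||\nabla w|^2\|_T\le(\osc w)^2+2\osc w\,\|\LL w\|_T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:smooth}]
By symmetry it suffices to treat $\varphi=\ln\psi_+$. Fix $\delta'\in(0,\delta]$ such that $\varphi$ is H\"older continuous with exponent $2\delta'$. For small $\eta\in\R^N$ put
\[
T:=|\eta|^{-2+2\delta},\qquad\zeta:=|\eta|^{\delta'},\qquad b:=(1-\delta)(1+8\delta)>1.
\]
Then $T^{1/2+4\delta}=|\eta|^{-b}$, and $T|\eta|^n\le\zeta^n$ for $n\ge2$. For $j\in\Z$ let $\varphi_j:=\varphi(\cdot+j\eta)-\varphi$. Subtract the equation $\frac12\Delta\varphi+\frac12|p+\nabla\varphi|^2=V$ from its translate. This gives
\begin{align}\label{eq:diff}
\LL\varphi_j+\tfrac12|\nabla\varphi_j|^2=V(\cdot+j\eta)-V.
\end{align}
Add the equations for $j$ and $-j$, and apply Dynkin's formula. The terms of first order in $\eta$ cancel, and we get
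\begin{align}\label{eq:EG}
\big\||\nabla\varphi_j|^2\big\|_T\le2\osc(\varphi_j+\varphi_{-j})+C_jT|\eta|^2\le C_j\zeta^2.
\end{align}

For $n\ge1$ let $w_n:=\sum_{j=0}^n(-1)^{n-j}\binom nj\varphi_j$ be the $n$-th difference of $\varphi$, and let $\mu_n:=\||\nabla w_n|^2\|_T^{1/2}$. By \eqref{eq:EG}, $\mu_n\le C_n\zeta$. Newton's formula says that $\varphi_j=\sum_{i=1}^n\binom jiw_i$ for $0\le j\le n$. Insert this in the quadratic term of \eqref{eq:diff} and take the $n$-th difference in $j$. The polynomial $\binom ji\binom j{i'}$ has degree $i+i'$, so only terms with $i+i'\ge n$ survive:
\[
|\LL w_n|\le C_n|\eta|^n+C_n\sum_{1\le i,i'\le n,\ i+i'\ge n}|\nabla w_i||\nabla w_{i'}|.
\]
Let $d:=d_{|\eta|^{-b}}(\varphi)$, so that $d_{|\eta|^{-b}}(w_n)\le2^nd$. For $n\ge2$, Lemma \ref{l:mix} and the Cauchy--Schwarz inequality yield
\[
\osc w_n+\mu_n\le C_n\Big(\zeta^n+d+\sum_{1\le i,i'\le n,\ i+i'\ge n}\mu_i\mu_{i'}\Big).
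\]
The terms which contain $\mu_n$ are at most $C_n\zeta\mu_n$ and can be absorbed for small $\eta$. Induction on $n$, starting from $\mu_1\le C\zeta$, now gives $\osc w_n+\mu_n\le C_n(\zeta^n+d)$ for $n\ge2$. Since $\E w_n=0$, the same bound holds for $\|w_n\|_\infty$.

Jackson's theorem \cite[Section 5.3]{Tim63} states that $d_K(\varphi)\le C_n\sup_{|\eta|\le1/K}\|w_n\|_\infty$. Therefore, for every $n\ge2$ and large $K$,
\[
d_K(\varphi)\le C_n\big(K^{-n\delta'}+d_{K^b}(\varphi)\big).
\]
Thus $d_K(\varphi)=O(K^{-t})$ implies $d_K(\varphi)=O(K^{-bt})$. The former holds for $t=2\delta'$, hence for every $t$. So the Fourier coefficients of $\varphi$ decay faster than any power.
\end{proof}

\subsection{Openness and Curvature}\label{s:open}
From now on we write $p_0:=\nabla\alpha(y)$ and let $p$ vary. We use the Nash--Moser theorem in the following form \cite[Theorem III.1.1.1]{Ham82}. Suppose that a smooth tame map between tame Fr\'echet spaces has an invertible derivative at every point of an open set, and that the inverses form a smooth tame family. Then the map is locally invertible, with smooth inverse.

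\begin{proposition}\label{p:open}
For $p$ near $p_0$ there are $H(p)\in\R$ and $\varphi_\pm(p,\cdot)\in C^\infty(\Omega)$, depending smoothly on $p$, such that $H(p_0)=0$ and
\begin{align}\label{eq:cell}
\tfrac12\Delta\varphi_\pm+\tfrac12|\pm p+\nabla\varphi_\pm|^2=V+H(p).
\end{align}
The Hessian $H''$ is positive definite, and $\nabla H(p_0)$ is a positive multiple of $y$.
\end{proposition}

\begin{proof}
Let $\rho\in C^\infty(\Omega)$ be any positive function with $\E\rho=1$, and let $p\in\R^2$. By Lemma \ref{l:linear} there is a unique smooth $w$ with $\E w=0$ such that $P:=p+\nabla w$ satisfies $\nabla\cdot(\rho P)=0$. Put $\varphi_\pm:=\frac12\ln\rho\pm w$. For any $w$ one has the identity
\begin{align}\label{eq:pm}
\tfrac12\Delta\varphi_\pm+\tfrac12|\pm p+\nabla\varphi_\pm|^2=\frac{\Delta\sqrt\rho}{2\sqrt\rho}+\frac12|P|^2\pm\frac{\nabla\cdot(\rho P)}{2\rho}.
\end{align}
For our $w$ both signs give the same function, which we call $\VV(\rho,p)$. The map
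\[
(\rho,\lambda,p)\mapsto(\VV(\rho,p)-\lambda,\,p),\qquad\lambda\in\R,
\]
is smooth tame. To invert its derivative, it suffices to do so for fixed $p$.

Let $\LL_\pm:=\frac1{2\rho}\nabla\cdot\rho\nabla\pm P\cdot\nabla$. Suppose that a variation $(\dot\rho,\dot\lambda)$ with $\E\dot\rho=0$ produces the variation $F$ of $\VV-\lambda$. By \eqref{eq:pm} and integration against $\rho$,
\begin{align}\label{eq:lin}
\LL_\pm\dot\varphi_\pm=F+\dot\lambda,\qquad\dot\lambda=-\E[\rho F],\qquad\dot\rho=\rho(\dot\varphi_++\dot\varphi_-).
\end{align}
By Lemma \ref{l:linear}, these relations and $\E\dot\rho=0$ determine $(\dot\rho,\dot\lambda)$ as a smooth tame function of $(\rho,p,F)$. Conversely, given $F$, define $(\dot\rho,\dot\lambda)$ by \eqref{eq:lin}. The difference of the two equations for $\dot\varphi_\pm$ is the linearisation of $\nabla\cdot(\rho P)=0$. So $(\dot\varphi_+-\dot\varphi_-)/2$ is the variation of $w$, up to a constant. Their sum then shows that the variation of $\VV-\lambda$ is $F$. Thus the Nash--Moser theorem applies.

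Normalise the Bloch pair of Proposition \ref{p:smooth} by
\begin{align}\label{eq:norm}
\E[\psi_+\psi_-]=1,\qquad\E\ln\psi_+=\E\ln\psi_-.
\end{align}
Then $\VV(\psi_+\psi_-,p_0)=V$. The local inverse, evaluated at $(V,p)$, gives $\rho(p)$ and $\lambda=H(p)$, and hence \eqref{eq:cell}.

For $\xi\in\R^2$ let $\partial_\xi$ denote the derivative with respect to $p$ in the direction $\xi$. Differentiating \eqref{eq:cell} once and twice, we find
\begin{align}\label{eq:corr}
\LL_+(\xi\cdot x+\partial_\xi\varphi_+)=\xi\cdot\nabla H,\qquad\LL_+\partial_\xi^2\varphi_++|\xi+\nabla\partial_\xi\varphi_+|^2=H''(\xi,\xi).
\end{align}
Integration against $\rho$ gives
\[
v:=\nabla H(p)=\E[\rho P],\qquad H''(\xi,\xi)=\E[\rho|\xi+\nabla\partial_\xi\varphi_+|^2]\ge(\min\rho)|\xi|^2.
\]
Also $p\cdot v=\E[\rho|P|^2]>0$.

If $H(p)=0$, then $e^{\varphi_\pm}$ is a Bloch pair, and Subsection \ref{s:coord} applies with $\nabla h=P$ and $\LL=\LL_+$. The field $\rho P-v$ is smooth and divergence-free and has mean zero. By (D) it has a smooth stream function on $\Omega$. Hence
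\begin{align}\label{eq:s}
s(x)=v^\perp\cdot x+O(1).
\end{align}
For $p=p_0$, \eqref{eq:wander} shows that $s(ry)=o(r)$, so $v^\perp\cdot y=0$. Since $p_0\cdot v>0$ and $p_0\cdot y>0$, the vector $v$ is a positive multiple of $y$.
\end{proof}

\subsection{The Local Limit Theorem}

\begin{proposition}\label{p:llt}
Let $p$ be near $p_0$ with $H(p)=0$. Put $v:=\nabla H(p)$ and $\Sigma:=H''(v^\perp,v^\perp)$. Then, as $n\to\infty$ through the reals,
\[
G(0,nv)=(1+o(1))(2\pi n\Sigma)^{-1/2},
\]
uniformly in $\omega$ and locally uniformly in $p$.
\end{proposition}

\begin{proof}
All estimates below have the stated uniformity. Let $z:=nv$, start $X$ at $0$, and let $\tau$ be its hitting time of the curve $\{h=h(z)\}$. By the first equation in \eqref{eq:corr} with $\xi=p$, the process $h(X_t)-(p\cdot v)t$ is a bounded term plus a martingale with bracket $O(t)$. So $\tau/n\to1$ in probability.

Now take $\xi=v^\perp$. By \eqref{eq:corr} and \eqref{eq:s}, $s(X_t)$ is a bounded term plus a martingale $M_t$ with
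\[
\langle M\rangle_t=\int_0^t|\xi+\nabla\partial_\xi\varphi_+|^2(\omega+AX_u)du.
\]
By the second equation in \eqref{eq:corr}, $\langle M\rangle_t-\Sigma t$ is again a bounded term plus a martingale with bracket $O(t)$. So $\langle M\rangle_\tau/n\to\Sigma$ in probability. Writing $M$ as a time-changed Brownian motion, we see that $s(X_\tau)/\sqrt n$ converges in law to a centred Gaussian with variance $\Sigma$.

The density of $s(X_\tau)$ is $\pi_n=E[q_{\tau'}(0,\cdot)]$. Here $\tau'$ is the time that a Brownian motion with unit drift needs to cover the distance $h(z)-h(0)$, so $E[1/\tau']\le C/n$. By \eqref{eq:aronson} and \eqref{eq:nash}, the functions $\sqrt n\,\pi_n(\sqrt n\,\cdot)$ are bounded and equicontinuous. They therefore converge locally uniformly to the Gaussian density.

Let $z_\sigma$ be the point with coordinates $(h,s)=(h(z),\sigma)$. The strong Markov property gives
\[
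G(0,z)=\int\pi_n(\sigma)G(z_\sigma,z)d\sigma,\qquad\text{and moreover}\qquad\int G(z_\sigma,z)d\sigma=1.
\]
The second identity holds because $q_t$ preserves Lebesgue measure and the Green function of Brownian motion with unit drift equals one to the right of the starting point. Both identities hold for points beyond the curve, and extend to $z$ by dominated convergence, since $G$ has only a logarithmic singularity. By \eqref{eq:Gbound}, the probability density $\sigma\mapsto G(z_\sigma,z)$ has uniformly exponential tails around $s(z)$. By \eqref{eq:s}, $s(z)$ is bounded. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Near $p_0$ the set $\{H=0\}$ is a smooth curve with normal $v$ and curvature $\Sigma/|v|^3>0$. So for $z$ in an open cone around $y$ there is a unique $p=p(z)$ on this curve for which $v$ is a positive multiple of $z$, and $p(z)$ is smooth. By \eqref{eq:G} and Proposition \ref{p:llt}, with $n=|z|/|v|$,
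\[
g(0,z,\omega)=(1+o(1))(2\pi n\Sigma)^{-1/2}\exp\{\varphi_+(p,\omega)+\varphi_-(p,\omega+Az)-p\cdot z\}.
\]
Hence $\alpha(z)=p(z)\cdot z$ on the cone. That is, $\alpha$ is the support function of the curve there. It follows that $\alpha$ is smooth on the cone, that $\nabla\alpha(z)=p(z)$, and that
\[
\Delta\alpha(z)=\frac{|v|^3}{\Sigma|z|}=\frac{|v|^2}{n\Sigma}>0.
\]
This is \eqref{eq:OZ} with $\psi_\pm(z,\cdot):=|v|^{-1/2}\exp\varphi_\pm(p(z),\cdot)$.

Let $\UU$ be the union of these cones over all admissible $y$. Lemma \ref{l:adm} gives (1). It remains to see that the functions $\psi_\pm$ agree on overlaps. For two Bloch pairs with the same $p$, the quotients of their components are continuous on $\Omega$ and are annihilated by $\LL_\pm$. They are constant by the strong maximum principle and the density of orbits. The constants are fixed by \eqref{eq:norm}, which the pairs $e^{\varphi_\pm}$ satisfy, and the pair determines $v=\E[\rho P]$.
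\end{proof}

\section{Appendix}

\subsection{Admissible Directions}

\begin{proof}[Proof of Lemma \ref{l:adm}]
The norm $\alpha$ is differentiable in all but countably many directions.

\emph{Condition (A1).} By symmetry it suffices to treat $W_+$, with $e$ pointing towards increasing angles. Let $\tilde\alpha(\vartheta):=\alpha(\cos\vartheta,\sin\vartheta)$. By convexity, $\tilde\alpha''+\tilde\alpha$ is a nonnegative periodic measure. Let $\Theta$ be its distribution function. For $n\ge1$ and powers of two $2^{-n}\le u\le U\le1$, put $\lambda:=2^{\delta n/2}u/U$. Call $\vartheta$ bad for $(n,u,U)$ if
\[
\Theta(\vartheta+u)-\Theta(\vartheta)>\lambda\big(\Theta(\vartheta+U)-\Theta(\vartheta)\big)+2^{-n}.
\]
This forces $\lambda<1$. Consider an interval $[\vartheta_1-U,\vartheta_1]$ with $\vartheta_1\in U\Z$. On it, the function $\Psi:=\Theta(\vartheta_1)-\Theta+2^{-n}$ is nonincreasing with values in $[2^{-n},C]$. If $[iu,(i+2)u]$ lies in this interval and some $\vartheta\in[iu,(i+1)u]$ is bad, then
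\[
\Psi((i+2)u)\le\Psi(\vartheta+u)<(1-\lambda)\Psi(\vartheta)\le(1-\lambda)\Psi(iu).
\]
This can happen for at most $Cn/\lambda$ values of $i$. So the bad angles in $[0,2\pi]$ are covered by $Cn/(\lambda U)=Cn2^{-\delta n/2}/u$ intervals of length $u$. The $(1-\delta/4)$-th powers of these lengths add up to at most $Cn2^{-\delta n/4}$. This is summable over all triples $(n,u,U)$. Hence, outside a set of dimension at most $1-\delta/4$, an angle is bad for only finitely many triples.

Let the angle $\vartheta$ of $y$ have this property, and put $\mu(u):=\Theta(\vartheta+u)-\Theta(\vartheta)$. Take $T^2\le2^n<2T^2$. For large $T$ we obtain
\[
\mu(u)\le CT^\delta(u/U)\mu(U)+T^{-2}\qquad\text{for all real }T^{-2}\le u\le U\le1.
\]
At the unit vector with angle $\vartheta+u$, the function $\beta$ equals $\int_0^u\sin(u-u')d\mu(u')$. So for $t>0$ in a bounded range,
\[
ct\mu(ct)\le\beta(y+te)\le Ct\mu(Ct).
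\]
Let $1\le r\le T$ and $S:=W_+(r)/r\in[c/r,C]$, so that $\beta(y+Se)=1/r$. For $t:=S(r/T)^{1/2}T^{-\delta}$ the last two displays give
\[
T\beta(y+te)\le CT^{1+\delta}(t/S)^2/r+C/T\le CT^{-\delta}\le1.
\]
Thus $W_+(T)\ge Tt$, which is (A1).

\emph{Condition (A2).} Write $\xi_k:=A^Tk$, and let $K$ be a power of two. By (D), the points $\xi_k$ with $|k|\le K$ are $cK^{-\nu}$-separated. So the sum of $1/|\xi_k|$ over those with $0<|\xi_k|\le K^{-\kappa/2}$ is at most $CK^{2\nu-\kappa/2}$. For each such $k$, the directions with $|y\cdot\xi_k|\le K^{-\kappa}$ are covered by two arcs of length $CK^{-\kappa}/|\xi_k|\ge1/K$. The $(1-\delta)$-th powers of all these lengths add up to at most $CK^{\delta+2\nu-3\kappa/2}$. By \eqref{eq:delta} this is summable over $K$. Outside a set of directions of dimension at most $1-\delta$, we therefore have
\begin{align}\label{eq:dio}
|\xi_k|^2+|y\cdot\xi_k|\ge c|k|^{-\kappa}\qquad\text{for all }k\ne0.
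\end{align}

Let $\chi_1$ and $\chi_2$ be smooth probability densities supported in the unit ball of $\R^N$ and in $[-1,1]^2$. Periodise the function $r^{\gamma N}\chi_1(r^\gamma(\cdot-\omega))$, evaluate it at $A(rt_1y+r^{1/2-2\delta}t_2e)$, and integrate against $\chi_2(t)dt$. The result differs from $1$ by at most
\[
\sum_{k\ne0}|\hat\chi_1(r^{-\gamma}k)|\,\big|\hat\chi_2(r\,y\cdot\xi_k,\ r^{1/2-2\delta}e\cdot\xi_k)\big|.
\]
For $|k|>r^{\gamma+\delta}$ the argument of $\hat\chi_1$ has norm at least $r^\delta$. For $|k|\le r^{\gamma+\delta}$ the argument of $\hat\chi_2$ has norm at least a positive power of $r$, by \eqref{eq:dio} and \eqref{eq:delta}. Both transforms decay rapidly, so the sum tends to zero. Hence, for large $r$ and every $\omega$, the set $AQ_r$ meets the ball of radius $r^{-\gamma}$ around $\omega$.
\end{proof}

\subsection{The Linear Equation}

\begin{proof}[Proof of Lemma \ref{l:linear}]
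Uniqueness follows on multiplying the homogeneous equation by $w$ and integrating. By (D) and Fourier series, we can write $F=\nabla\cdot\Phi$ and $J=\E J+(\nabla S)^\perp$, where $\Phi$ and $S$ are obtained with a loss of $\nu$ derivatives in the Sobolev scale of $\Omega$. The equation becomes
\[
\nabla\cdot(B\nabla w)+(\E J)\cdot\nabla w=\nabla\cdot\Phi,
\]
where $B$ is $\rho/2$ times the identity plus a skew-symmetric matrix with entries $\pm S$. Add $\epsilon$ times the Laplacian of the torus $\Omega$. The new equation is elliptic, and by the Lax--Milgram lemma it has a smooth solution with mean zero. Apply a derivative $\partial^n$ of order $n$ on $\Omega$, and test with $\partial^nw$. The constant drift drops out. With the standard interpolation inequalities we get, uniformly in $\epsilon$, $\|\nabla w\|_{L^2}\le C\|\Phi\|_{L^2}$ and
\[
\|\nabla w\|_{H^n}\le C_n\big(\|\Phi\|_{H^n}+\|B\|_{C^1}\|\nabla w\|_{H^{n-1}}+\|B\|_{C^n}\|\nabla w\|_{L^2}\big).
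\]
The middle term is absorbed by interpolation between $H^n$ and $L^2$. Using (D) once more,
\[
\|w\|_{H^{n-\nu}}\le C\|\nabla w\|_{H^n}\le C_n\big(\|\Phi\|_{H^n}+\|B\|_{C^n}\|\Phi\|_{L^2}\big),
\]
where $C_n$ depends on $B$ only through $\min\rho$ and $\|B\|_{C^1}$. Letting $\epsilon\to0$ gives a smooth solution which satisfies this tame estimate. Applied to differences of solutions, the estimate also shows that the solution map is continuous. A continuous tame family of inverses of a smooth tame family of linear maps is smooth tame \cite[Theorem II.3.1.1]{Ham82}.
\end{proof}

\subsection{Minimisers and Free Energy}

\begin{proof}[Proof of Corollary \ref{c:var}]
Let $p=\nabla\alpha(y)$, and let $\rho$, $P$, $v$ be as in Subsection \ref{s:open}. By \eqref{eq:pm}, $V=\Delta\sqrt\rho/(2\sqrt\rho)+|P|^2/2$. For any pair $(f,\phi)$ in \eqref{eq:var}, integration by parts gives
\[
\E\bigg[\frac{|\nabla f|^2}{8f}+Vf\bigg]=\frac12\E\Big[\rho\big|\nabla\sqrt{f/\rho}\big|^2\Big]+\frac12\E[f|P|^2],\qquad\E[\phi\cdot P]=p\cdot y=\alpha(y).
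\]
By the Cauchy--Schwarz inequality, the expression in \eqref{eq:var} is at least $\alpha(y)$. Equality holds exactly when $\nabla(f/\rho)=0$ and $\phi$ is a constant multiple of $fP$. By ergodicity, this means $f=\rho$ and $\phi=(|y|/|v|)\rho P$. This field is divergence-free and has mean $y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:free}]
Let $p$ belong to one of the neighbourhoods in Proposition \ref{p:open}. By \eqref{eq:cell},
\[
\exp\Big\{p\cdot Z_t+\varphi_+(p,\omega+AZ_t)-tH(p)-\int_0^tV_\omega(Z_s)ds\Big\}
\]
is a martingale for Brownian motion without drift. Since $\varphi_+(p,\cdot)$ is bounded, the Cameron--Martin formula gives the claim with $\Lambda(p)=H(p)-|p|^2/2$. The claim determines $\Lambda$, so the local definitions agree.
\end{proof}

\begin{thebibliography}{LXZZ26}
\small

\bibitem[Ale97]{Ale97} K.~S. Alexander, \emph{Approximation of subadditive functions and convergence rates in limiting-shape results}, Ann. Probab. \textbf{25} (1997), 30--55.

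\bibitem[AN01]{AN01} G.~Alessandrini and V.~Nesi, \emph{Univalent $\sigma$-harmonic mappings}, Arch. Ration. Mech. Anal. \textbf{158} (2001), 155--171.

\bibitem[Aro67]{Aro67} D.~G. Aronson, \emph{Bounds for the fundamental solution of a parabolic equation}, Bull. Amer. Math. Soc. \textbf{73} (1967), 890--896.

\bibitem[Bab88]{Bab88} M.~Babillot, \emph{Th\'eorie du renouvellement pour des cha\^{\i}nes semi-markoviennes transientes}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{24} (1988), 507--569.

\bibitem[Ban94]{Ban94} V.~Bangert, \emph{Geodesic rays, Busemann functions and monotone twist maps}, Calc. Var. Partial Differential Equations \textbf{2} (1994), 49--63.

\bibitem[EG01]{EG01} L.~C. Evans and D.~Gomes, \emph{Effective Hamiltonians and averaging for Hamiltonian dynamics I}, Arch. Ration. Mech. Anal. \textbf{157} (2001), 1--33.

\bibitem[Fom01]{Fom01} S.~Fomin, \emph{Loop-erased walks and total positivity}, Trans. Amer. Math. Soc. \textbf{353} (2001), 3563--3583.

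\bibitem[FSW90]{FSW90} J.~Fr\"ohlich, T.~Spencer, and P.~Wittwer, \emph{Localization for a class of one dimensional quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. \textbf{132} (1990), 5--25.

\bibitem[Ham82]{Ham82} R.~S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. (N.S.) \textbf{7} (1982), 65--222.

\bibitem[HW53]{HW53} P.~Hartman and A.~Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. \textbf{75} (1953), 449--476.

\bibitem[IV12]{IV12} D.~Ioffe and Y.~Velenik, \emph{Crossing random walks and stretched polymers at weak disorder}, Ann. Probab. \textbf{40} (2012), 714--742.

\bibitem[Koz78]{Koz78} S.~M. Kozlov, \emph{Averaging of differential operators with almost periodic rapidly oscillating coefficients}, Mat. Sb. \textbf{107} (1978), 199--217.

\bibitem[Koz83a]{Koz83a} S.~M. Kozlov, \emph{Ground states of quasiperiodic operators}, Dokl. Akad. Nauk SSSR \textbf{271} (1983), 532--536.

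\bibitem[Koz83b]{Koz83b} S.~M. Kozlov, \emph{Reducibility of quasiperiodic differential operators and averaging}, Tr. Mosk. Mat. Obs. \textbf{46} (1983), 99--123.

\bibitem[KS19]{KS19} Yu.~Karpeshina and R.~Shterenberg, \emph{Extended states for the Schr\"odinger operator with quasi-periodic potential in dimension two}, Mem. Amer. Math. Soc. \textbf{258} (2019), arXiv:1408.5660.

\bibitem[LS03]{LS03} P.-L. Lions and P.~E. Souganidis, \emph{Correctors for the homogenization of Hamilton--Jacobi equations in the stationary ergodic setting}, Comm. Pure Appl. Math. \textbf{56} (2003), 1501--1524.

\bibitem[LXZZ26]{LXZZ26} X.~Liang, L.~Xu, Q.~Zhou, and T.~Zhou, \emph{An upper bound for the mean speed of transition fronts and unbounded front widths for Fisher KPP equations in almost periodic media}, arXiv:2609.30760.

\bibitem[MT03]{MT03} M.~Murata and T.~Tsuchida, \emph{Asymptotics of Green functions and Martin boundaries for elliptic operators with periodic coefficients}, J. Differential Equations \textbf{195} (2003), 82--118.

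\bibitem[Nas58]{Nas58} J.~Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. \textbf{80} (1958), 931--954.

\bibitem[Rue14]{Rue14} J.~Rue\ss, \emph{A variational formula for the Lyapunov exponent of Brownian motion in stationary ergodic potential}, ALEA Lat. Am. J. Probab. Math. Stat. \textbf{11} (2014).

\bibitem[Sch88]{Sch88} C.~Schroeder, \emph{Green's functions for the Schr\"odinger operator with periodic potential}, J. Funct. Anal. \textbf{77} (1988), 60--87.

\bibitem[Szn98]{Szn98} A.-S. Sznitman, \emph{Brownian motion, obstacles and random media}, Springer-Verlag, Berlin, 1998.

\bibitem[Tes18]{Tes18} R.~Tessera, \emph{Speed of convergence in first passage percolation and geodesicity of the average distance}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{54} (2018), arXiv:1410.1701.

\bibitem[Tim63]{Tim63} A.~F. Timan, \emph{Theory of approximation of functions of a real variable}, Pergamon Press, Oxford, 1963.

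\bibitem[Zyg13]{Zyg13} N.~Zygouras, \emph{Strong disorder in semidirected random polymers}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{49} (2013), 753--780.

\end{thebibliography}

\end{document}
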